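\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assm}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}

\title[Failure of the LAP and Simon's $L^2$ conjecture]{Failure of the limiting amplitude principle for slowly decaying coefficients: a counterexample to Simon's $L^2$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d\ge2$, we construct a smooth potential $V=O(|x|^{-2/3}\log^3|x|)$ for which $-\Delta+V$ has purely singular continuous spectrum. This disproves Simon's conjecture that the condition $\int|x|^{1-d}V^2\,dx<\infty$ preserves the absolutely continuous spectrum. It also disproves the weaker version with a pointwise bound. The same result holds for the wave equation with variable speed. In such a medium, a time-harmonic source radiates no power at almost every frequency, and the limiting amplitude principle fails on a dense set of frequencies. The proof rests on an almost perfect broadband mirror assembled from weak curved waveguides.
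\end{abstract}

\maketitle

\section{Introduction}

The limiting amplitude principle (LAP) says that a wave driven by a time-harmonic source settles to the radiating solution of the Helmholtz equation. Arnold, Geevers, Perugia and Ponomarev \cite{AGPP} proved it, with convergence rates, for nontrapping coefficients that are constant outside a bounded set. Earlier work of Eidus \cite{Eidus} allows coefficients that approach constants sufficiently fast. It is natural to ask how fast is necessary.

Behind every form of the LAP lies the fact that waves can leave towards infinity. In spectral terms, the operator must have absolutely continuous (a.c.) spectrum. For Schr\"odinger operators on the line, square integrability of the potential is enough for this. Simon \cite[Problem 8]{Simon2000} conjectured the analogous statement for $d\ge2$: if
\begin{equation}\label{eq:simon}
\int_{\R^d}|x|^{1-d}\,V(x)^2\,dx<\infty,
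\end{equation}
then $-\Delta+V$ has a.c.\ spectrum of infinite multiplicity on $[0,\infty)$. A much studied special case is $|V(x)|\le C(1+|x|)^{-\gamma}$ with $\gamma>1/2$; see \cite{DenSurvey}. We show that the conjecture is false, even in this special case, and we draw the consequences for the LAP.

\medskip
{\bf Main results.} For a frequency $\omega>0$, a coefficient $\beta=1-V$ and a compactly supported source $F\in L^2(\R^d)$, consider the frequency-domain problem
\begin{equation}\label{eq:helm}
-\omega^2U-\beta^{-1}\Delta U=F,\qquad \lim_{r\to\infty}\int_{|x|=r}|\partial_rU-i\omega U|^2=0,
\end{equation}
and the time-domain problem
\begin{equation}\label{eq:wave}
\partial_t^2u-\beta^{-1}\Delta u=e^{-i\omega t}F,\qquad u(\cdot,0)=\partial_tu(\cdot,0)=0.
\end{equation}
The energy of $u$ is $\mathcal E(t):=\int(\beta|\partial_tu|^2+|\nabla u|^2)\,dx$. We work with the following class of perturbations.

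\begin{assm}\label{assm}
{\bf (smooth, slowly decaying perturbation)} Let $d\ge2$. The function $V\in C^\infty(\R^d)$ satisfies $0\le V\le1/2$ and, for every multi-index $\alpha$,
\[
\partial^\alpha V(x)=o\big(|x|^{-(2+|\alpha|)/3}\log^3|x|\big),\qquad |x|\to\infty .
\]
\end{assm}

Let $\cV$ be the set of these functions. The seminorms
\[
\sup_x\,(2+|x|)^{(2+|\alpha|)/3}\log^{-3}(2+|x|)\,|\partial^\alpha V(x)|
\]
make $\cV$ a complete metric space. Its compactly supported elements are dense.

\begin{thm}\label{thm:spec}
Let $d\ge2$. For all $V$ in a dense $G_\delta$ subset of $\cV$, the operators
\[
-\Delta+V\ \text{ on }L^2(\R^d),\qquad\quad P:=-\beta^{-1}\Delta\ \text{ on }L^2(\R^d,\beta\,dx)
\]
both have spectrum $[0,\infty)$, and this spectrum is purely singular continuous.
\end{thm}

Every $V\in\cV$ satisfies \eqref{eq:simon} and is $O(|x|^{-\gamma})$ for all $\gamma<2/3$. Hence Theorem~\ref{thm:spec} disproves both forms of the conjecture, in every dimension $d\ge2$ and with arbitrarily small potentials.

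\begin{thm}\label{thm:LAP}
Let $V$ be as in Theorem~\ref{thm:spec}, and let $u$ solve \eqref{eq:wave}.
\begin{itemize}
\item[(a)] For every compactly supported $F\in L^2(\R^d)$ and almost every $\omega>0$, we have $\mathcal E(t)=o(t)$ as $t\to\infty$. If in addition $e^{i\omega t}u(\cdot,t)$ converges in $L^2_{\rm loc}$ to a solution $U$ of \eqref{eq:helm}, then $U$ has no far field: $\int_{|x|=r}|U|^2\to0$.
\item[(b)] Let $\Omega$ be a bounded domain. For every $F$ in a dense $G_\delta$ subset of $L^2(\Omega)$, there is a dense $G_\delta$ set of frequencies $\omega>0$ at which $\sup_{t>0}\|u(\cdot,t)\|_{L^2(\Omega)}=\infty$. The LAP fails at all these frequencies.
\end{itemize}
\end{thm}

For comparison, if $V$ has compact support and $F\ne0$, then $\mathcal E(t)$ grows linearly for almost every $\omega$.

\begin{rem}\label{rem:sharp}
The exponent $2/3$ is optimal within the scale of conditions $\partial^\alpha V=O(|x|^{-\gamma-|\alpha|/3})$. Indeed, if $\gamma>2/3$, then $\nabla V=O(|x|^{-1-\epsilon})$ for some $\epsilon>0$. The positive spectrum of $-\Delta+V$ is then purely a.c.\ by a theorem of Lavine \cite{Lavine}. We do not determine the optimal exponent when only $|V|$ is bounded; see Table~\ref{tab}.
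\end{rem}

\begin{table}[ht]
\begin{tabular}{|c|c|c|}
\hline
 & $d=1$ & $d\ge2$\\ \hline
$\gamma>1$ & yes & yes \cite{Agmon}\\ \hline
$2/3\le\gamma\le1$ & yes \cite{CK,Remling} & not decided here\\ \hline
$1/2<\gamma<2/3$ & yes \cite{CK,Remling} & {\bf no} (Theorem~\ref{thm:spec})\\ \hline
$\gamma\le1/2$ & no \cite{KLS} & no (Theorem~\ref{thm:spec})\\ \hline
\end{tabular}
\medskip
\caption{\small Does $V=O(|x|^{-\gamma})$ guarantee that $-\Delta+V$ has a.c.\ spectrum?}\label{tab}
\end{table}

{\bf Previous results.} In one dimension, Christ and Kiselev \cite{CK} and Remling \cite{Remling} proved that the a.c.\ spectrum survives when $\gamma>1/2$. Deift and Killip \cite{DK} extended this to $V\in L^2$. Random potentials show that the exponent $1/2$ is sharp \cite{KLS}.

For $d\ge2$, the short-range case $\gamma>1$ is classical \cite{Agmon}. Positive results beyond it use additional structure. Besides the gradient conditions of long-range theory \cite{Lavine}, we mention oscillating potentials and potentials in divergence form \cite{LNS,Den04}, potentials with controlled angular derivatives \cite{Perelman}, and random potentials \cite{Bourgain}. We are not aware of an earlier counterexample under \eqref{eq:simon}.

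Several ingredients of our proof are borrowed. The destruction of a.c.\ spectrum by widely spaced reflectors goes back to Pearson \cite{Pearson} and to Simon and Spencer \cite{SS}. The category argument follows Simon \cite{Wonder}. Gaussian beams, and the width $R^{1/3}$ of a wave guided along a curve of radius $R$, are familiar from whispering gallery modes \cite{BB}. Adiabatic tapers are standard in fibre optics \cite{SL}.

The new ingredient is the reflector itself. It has three features.
\begin{itemize}
\item It does not rely on backscattering, which is too weak when $\gamma>1/2$. The outgoing wave is collected into many waveguides, and each guide makes a U-turn.
\item A guide of width $w$ needs a potential of size $w^{-2}$ to confine the wave, and of size $w/R$ to bend it on the scale $R$. The choice $w=R^{1/3}$ gives $R^{-2/3}$.
\item All guides are tuned to produce the same phase shift, at all frequencies at once. The returning waves therefore recombine into a smooth incoming wave.
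\end{itemize}

\medskip
{\bf Outline.} Section~\ref{sec:aux} states the reflection result and recalls some scattering theory. The two theorems are deduced in Section~\ref{sec:main}. The reflector is constructed in Section~\ref{sec:mirror}, with three technical lemmas placed in Appendix~\ref{app}. Section~\ref{sec:conc} lists open questions.

\section{Reflection and scattering results}\label{sec:aux}

We treat the two operators together by setting
\[
\mathcal L_{V,\omega}:=-\Delta+qV-\omega^2,
\]
where $q=1$ for $-\Delta+V$ and $q=\omega^2$ for $P$. Throughout, $I\subset(0,\infty)$ is a compact interval, $r=|x|$, and $\|\cdot\|$ is the $L^2$ norm.

We write points of $\Sp^{d-1}$ as $(\xi\cos\theta,\sin\theta)$, with $\xi\in\Sp^{d-2}$ and latitude $\theta\in[-\pi/2,\pi/2]$. For $d=2$, this means $\xi=\pm1$. Reflection in the equator is denoted by
\[
(\cM a)(\theta,\xi):=a(-\theta,\xi).
\]
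The following proposition, proven in Section~\ref{sec:mirror}, is the core of the paper.

\begin{prop}\label{prop:mirror}
Fix $I$ and $0<\delta<1/4$. For all large $R$, there exist a smooth function $W_R\ge0$ supported in $\{R\le r\le8R\}$ and a real function $\Theta_R\in C^1(I)$ with the following properties.
\begin{itemize}
\item[(i)] $|\partial^\alpha W_R|\le C_\alpha R^{-(2+|\alpha|)/3}\log^2R$ for every $\alpha$, with $C_\alpha$ independent of $R$.
\item[(ii)] $\Theta_R'/R$ converges uniformly on $I$ to a positive constant.
\item[(iii)] Let $\omega\in I$, and let $a\in C^\infty(\Sp^{d-1})$ be supported in $\{\delta\le|\theta|\le\pi/2-\delta\}$. There is a smooth function $\Phi$ on $\{r\ge R/2\}$, vanishing for $r\ge8R$, such that
\begin{gather}
\Phi=r^{-\frac{d-1}2}\big(e^{i\omega r}a+e^{-i\omega r}e^{i\Theta_R(\omega)}\cM a\big)\quad\text{for }R/2\le r\le R,\label{eq:Phi1}\\
\|\Phi\|\le\big(C_0\|a\|+o(1)\big)R^{1/2},\qquad \|\mathcal L_{W_R,\omega}\Phi\|=o(R^{-1/2}).\label{eq:Phi2}
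\end{gather}
\end{itemize}
The constant $C_0$ is absolute. The $o$-terms are uniform for $\omega\in I$ and for $a$ in bounded subsets of $C^\infty(\Sp^{d-1})$.
\end{prop}

We also need the standard description of stationary scattering by a compactly supported potential; see \cite{Melrose,Yafaev}. Let $\mathcal A$ denote composition with the antipodal map of $\Sp^{d-1}$.

\begin{prop}\label{prop:scat}
Let $V_0,f\in C_c^\infty(\R^d)$, with $V_0$ real. For $\omega\in I$, there are a function $A_\omega$ on $\Sp^{d-1}$ and a unitary operator $S_\omega=i^{1-d}\mathcal A+K_\omega$ on $L^2(\Sp^{d-1})$ with the following property. For every $a_-\in C^\infty(\Sp^{d-1})$, the equation $\mathcal L_{V_0,\omega}U=f$ has a smooth solution satisfying
\begin{equation}\label{eq:far}
U=r^{-\frac{d-1}2}\big(e^{i\omega r}a_++e^{-i\omega r}a_-\big)+O\big(r^{-\frac{d+1}2}\big),\qquad a_+=A_\omega+S_\omega a_- .
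\end{equation}
The radial derivative of the remainder obeys the same bound. The function $A_\omega$ and the kernel of $K_\omega$ are smooth, and they depend continuously on $\omega$ in $C^\infty$. The remainder bounds and the local bounds on $U$ are uniform for $\omega\in I$ and for $a_-$ in bounded subsets of $C^\infty$.
\end{prop}

\section{Proof of Theorems~\ref{thm:spec} and~\ref{thm:LAP}}\label{sec:main}

In Step~1, we surround a compactly supported perturbation by the reflector. This gives compactly supported approximate solutions for most frequencies. Step~2 turns them into a statement about spectral measures, and Step~3 passes to the time domain.

\subsection{Step 1: Approximate solutions inside the reflector}

\begin{lem}\label{lem:quasi}
Let $V_0\in\cV$ have compact support, and let $f\in C_c^\infty(\R^d)$ and $\tau>0$. There is $C_1>0$ such that the following holds for every $\delta\in(0,1/4)$ and all $R\ge R_0(\delta)$. For all $\omega\in I$ outside a set of measure at most $\tau$, there is $\Psi\in C_c^\infty(\R^d)$ with
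\[
\|\Psi\|\le C_1R^{1/2},\qquad \|\mathcal L_{V_0+W_R,\omega}\Psi-f\|\le C_1\delta^{1/2}R^{-1/2}.
\]
\end{lem}

\begin{proof}
We look for a solution \eqref{eq:far} with $a_-=e^{i\Theta_R}\cM a_+$. With $z:=e^{-i\Theta_R(\omega)}$, this condition reads
\begin{equation}\label{eq:close}
(z-\cM S_\omega)a_-=\cM A_\omega .
\end{equation}
Since $(\cM\mathcal A)^2=1$ and $K_\omega$ is compact, the unitary operator $\cM S_\omega$ has essential spectrum in $\{\pm i^{1-d}\}$. In particular, its spectrum is countable. Therefore
\[
\mathcal G:=\{(\omega,z)\in I\times\Sp^1:\ z\notin\operatorname{spec}(\cM S_\omega),\ z\ne\pm i^{1-d}\}
\]
is open and has full measure. Give $\Sp^1$ total mass one. Choose a compact set $\mathcal G_0\subset\mathcal G$ whose interior has measure greater than $|I|-\tau$. It does not depend on $\delta$.

For $(\omega,z)\in\mathcal G_0$, the solution of \eqref{eq:close} is uniformly bounded in $L^2$. The identity
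\[
a_-=(z-i^{1-d}\cM\mathcal A)^{-1}\cM(A_\omega+K_\omega a_-)
\]
then shows that $a_-$, and hence $a_+$, is uniformly bounded in $C^\infty$.

Let $T>0$ be the limit in Proposition~\ref{prop:mirror}(ii). For every interval $J\subset I$ and every integer $n\ne0$,
\[
\int_Je^{in\Theta_R}\,d\omega=\frac1{TR}\int_J\Theta_R'\,e^{in\Theta_R}\,d\omega+o(1)\longrightarrow0 .
\]
Thus the points $(\omega,e^{-i\Theta_R(\omega)})$ equidistribute in $I\times\Sp^1$ as $R\to\infty$. For large $R$, they lie in $\mathcal G_0$ for all $\omega$ outside a set of measure at most $\tau$. Fix such an $\omega$, and let $U$ be the corresponding solution \eqref{eq:far}.

Let $\zeta(\theta)\in[0,1]$ be an even cutoff supported in $\delta\le|\theta|\le\pi/2-\delta$ and equal to one for $2\delta\le|\theta|\le\pi/2-2\delta$. Let $\Phi$ be given by Proposition~\ref{prop:mirror} with $a=\zeta a_+$. Since $\zeta$ commutes with $\cM$, \eqref{eq:Phi1} and \eqref{eq:far} give, on the shell $R/2\le r\le R$,
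\begin{equation}\label{eq:mismatch}
\|U-\Phi\|+\|\partial_r(U-\Phi)\|\le\big(C\delta^{1/2}+o(1)\big)R^{1/2},
\end{equation}
where $C$ is independent of $\delta$. Take a cutoff $\chi=\chi(r/R)$ that equals one for $r\le2R/3$ and zero for $r\ge3R/4$. Put $\Psi:=\chi U+(1-\chi)\Phi$. For large $R$,
\[
\mathcal L_{V_0+W_R,\omega}\Psi-f=(1-\chi)\mathcal L_{W_R,\omega}\Phi-[\Delta,\chi](U-\Phi).
\]
The commutator involves only $\partial_r$ and has coefficients $O(R^{-1})$. Moreover, $\|\chi U\|\le CR^{1/2}$. Both estimates now follow from \eqref{eq:Phi2} and \eqref{eq:mismatch}.
\end{proof}

\subsection{Step 2: Proof of Theorem~\ref{thm:spec}}

Let $H_V$ be either $-\Delta+V$ or the operator $\beta^{-1/2}(-\Delta)\beta^{-1/2}$ on $L^2(\R^d)$, which is unitarily equivalent to $P$. In both cases, the resolvent at nonreal points depends continuously in norm on $V\in\cV$. In the second case, this follows from
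\[
(H_V-z)^{-1}=\beta^{1/2}(-\Delta-z\beta)^{-1}\beta^{1/2}.
\]
Both operators are nonnegative and have trivial kernel. Since $V\to0$ at infinity, their spectrum is $[0,\infty)$.

Fix $F\in C_c^\infty(\R^d)$, and let $\mu$ be its spectral measure for $H_V$. Define
\[
D_V(\omega,\eta):=\eta\,\|(H_V-\omega^2-i\eta)^{-1}F\|^2=\int\frac{\eta\,d\mu(\lambda)}{(\lambda-\omega^2)^2+\eta^2}.
\]
For each $n\ge1$, the set
\[
\mathcal O_n:=\Big\{V\in\cV:\ \int_I\min\{1,D_V(\omega,\eta)\}\,d\omega<\frac1n\ \text{ for some }\eta\in(0,1/n)\Big\}
\]
is open. We claim that it is dense.

Let $V_0\in\cV$ have compact support, and put $V:=V_0+W_R$. By Proposition~\ref{prop:mirror}(i), for fixed $\delta$ we have $V\in\cV$ for large $R$, and $V\to V_0$ in $\cV$ as $R\to\infty$. Apply Lemma~\ref{lem:quasi} with $\tau=1/(2n)$. Take $f=F$ in the first case and $f=(1-V_0)^{1/2}F$ in the second. In the second case, also replace $\Psi$ by $\beta^{1/2}\Psi$. For $\omega$ outside a set of measure $\tau$, we obtain
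\[
(H_V-\omega^2)\Psi=F+g,\qquad\|\Psi\|\le C_1R^{1/2},\qquad\|g\|\le2C_1\delta^{1/2}R^{-1/2}.
\]
With $\eta:=\delta^{1/2}/R$, the spectral theorem gives
\[
\|(H_V-\omega^2-i\eta)^{-1}F\|\le\|\Psi\|+\eta^{-1}\|g\|\le3C_1R^{1/2}.
\]
Hence $D_V(\omega,\eta)\le9C_1^2\delta^{1/2}$. As $C_1$ does not depend on $\delta$, we can choose $\delta$ so that $9C_1^2\delta^{1/2}|I|<1/(2n)$. Then $V\in\mathcal O_n$ for all large $R$, and the claim follows.

As $\eta\to0$, $D_V(\omega,\eta)$ tends to $\pi\frac{d\mu_{\rm ac}}{d\lambda}(\omega^2)$ for almost every $\omega$. So if $V\in\bigcap_n\mathcal O_n$, Fatou's lemma shows that $\mu$ has no a.c.\ part on $I^2:=\{\omega^2:\omega\in I\}$.

To exclude eigenvalues, note that $\eta D_V(\omega,\eta)$ decreases to $\mu(\{\omega^2\})$ as $\eta\downarrow0$. By compactness of $I$,
\[
\max_{\omega\in I}\mu(\{\omega^2\})=\inf_{\eta>0}\,\max_{\omega\in I}\,\eta D_V(\omega,\eta).
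\]
The right-hand side is upper semicontinuous in $V$. It vanishes for compactly supported $V$, by Rellich's uniqueness theorem and unique continuation. Thus $\mu$ has no atoms in $I^2$ for all $V$ in a dense $G_\delta$ set.

Finally, intersect these sets over both operators, over $I=[1/m,m]$ with $m\ge2$, and over a countable family of functions $F$ that is dense in $L^2$. Baire's theorem completes the proof. \qed

\subsection{Step 3: Proof of Theorem~\ref{thm:LAP}}

Here norms and inner products are those of $L^2(\beta\,dx)$. Let $\nu$ be the spectral measure of $F$ for $\sqrt P$. It is singular by Theorem~\ref{thm:spec}. Duhamel's formula gives
\[
(\partial_t\mp i\sqrt P)u(t)=\int_0^te^{\mp i(t-s)\sqrt P}e^{-i\omega s}F\,ds .
\]
By the parallelogram law,
\[
\frac{\mathcal E(t)}t=\frac2t\sum_\pm\int\frac{\sin^2(t(\lambda\pm\omega)/2)}{(\lambda\pm\omega)^2}\,d\nu(\lambda)
\le C\int\frac{t\,d\nu(\lambda)}{1+t^2(\lambda-\omega)^2}+\frac{2\|F\|^2}{\omega^2t}.
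\]
The Poisson integral of a singular measure tends to zero almost everywhere. Hence $\mathcal E(t)=o(t)$ for almost every $\omega$.

Next, taking the Laplace transform of \eqref{eq:wave} yields
\begin{equation}\label{eq:abel}
m(\omega,\eta):=\big\langle(P-(\omega+i\eta)^2)^{-1}F,F\big\rangle=\eta\int_0^\infty e^{-\eta t}\big\langle e^{i\omega t}u(t),F\big\rangle\,dt .
\end{equation}
The point $(\omega+i\eta)^2$ approaches $\omega^2$ nontangentially as $\eta\to0$. Since the spectrum is singular, $\im m(\omega,\eta)\to0$ for Lebesgue-almost every $\omega$. On the other hand, $\im m(\omega,\eta)\to\infty$ for $\nu$-almost every $\omega$.

Suppose that $\im m(\omega,\eta)\to0$ and that $e^{i\omega t}u\to U$ in $L^2_{\rm loc}$, where $U$ solves \eqref{eq:helm}. Then $\im\langle U,F\rangle=0$ by \eqref{eq:abel}. Green's formula gives $\im\int_{|x|=r}\overline U\partial_rU=0$ for large $r$. The radiation condition therefore becomes $\int_{|x|=r}(|\partial_rU|^2+\omega^2|U|^2)\to0$. This proves (a).

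For (b), let $J\subset(0,\infty)$ be a bounded open interval. The functions $F\in L^2(\Omega)$ with $1_J(\sqrt P)F=0$ form a closed subspace, and we check that it is proper. If it were not, every $h$ in the range of $1_J(\sqrt P)$ would vanish on $\Omega$. So would $\cosh(t\sqrt P)h$, which solves the elliptic equation $(\partial_t^2+\beta^{-1}\Delta)w=0$. Unique continuation would give $h=0$, contradicting $\operatorname{spec}P=[0,\infty)$.

Letting $J$ run over the intervals with rational endpoints, we find that $\operatorname{supp}\nu=[0,\infty)$ for all $F$ in a dense $G_\delta$ subset of $L^2(\Omega)$. For such $F$, the set
\[
\{\omega>0:\ \sup_{0<\eta<1}|m(\omega,\eta)|=\infty\}
\]
is a $G_\delta$ of full $\nu$-measure, so it is dense. At each of its points, \eqref{eq:abel} shows that $\|u(t)\|_{L^2(\Omega)}$ is unbounded. \qed

\section{Proof of Proposition~\ref{prop:mirror}}\label{sec:mirror}

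We use the parameters
\[
\eps:=R^{-1/3},\qquad M:=\log R,\qquad\vartheta:=\eps^2M,\qquad\rho:=r/R,\qquad\theta_j:=j\vartheta\quad(j\in\mathbb Z).
\]
The notation $\tO(X)$ stands for $O(XM^C)$. The constants may depend on $\delta$, $I$ and finitely many derivatives of $a$, but not on $R$, $\omega$ or $j$. All waves below have norm $O(R^{1/2})$. We shall make the residual
\begin{equation}\label{eq:goal}
\tO(\eps^4R^{1/2})=\tO(R^{-5/6})=o(R^{-1/2}).
\end{equation}

\subsection{Reduction to the plane}

The potential will depend only on $(r,\theta)$, which we regard as polar coordinates in a half-plane with Laplacian $\Delta_2$. Set
\[
\Phi=(r\cos\theta)^{-\frac{d-2}2}v,\qquad b:=(\cos\theta)^{\frac{d-2}2}a,\qquad b_-:=e^{i\Theta_R}\cM b .
\]
Then $\|\Phi\|$ is the norm of $v$ in $L^2(r\,dr\,d\theta\,d\xi)$, and
\[
\Delta\Phi=(r\cos\theta)^{-\frac{d-2}2}\Big(\Delta_2+\frac{\Delta_\xi-(d-2)(d-4)/4}{r^2\cos^2\theta}\Big)v .
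\]
Our function $v$ will be supported in $|\theta|\le\pi/2-\delta/4$. It will be linear in $b$, with $\xi$ entering only as a parameter. The second term in the bracket thus contributes $O(R^{-2}R^{1/2})$, which is negligible. We suppress $\xi$ and work with
\[
\mathcal L:=-\Delta_2+qW_R-\omega^2 .
\]
Condition \eqref{eq:Phi1} becomes $v=r^{-1/2}(e^{i\omega r}b+e^{-i\omega r}b_-)$ for $1/2\le\rho\le1$.

\subsection{The potential}

It consists of a taper, which concentrates the wave near the rays $\theta=\theta_j$, and of guides joining the ray $\theta_j$ to the ray $-\theta_j$.

\smallskip
\underline{The taper.} Fix a smooth, even, $1$-periodic function $Q$ that is nondecreasing on $[0,1/2]$ and equals $t^2$ for $|t|\le1/4$. Fix a smooth function $g$ with values in $[0,1]$, equal to zero for $\rho\le1$ and to one for $\rho\ge2$. Let $\chi_0(\theta)\in[0,1]$ equal one for $|\theta|\le\pi/2-\delta/2$ and vanish near the poles. Define
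\[
W^T:=\eps^2M^2g(\rho)\rho^2\,Q(\theta/\vartheta)\,\chi_0(\theta).
\]

\underline{The guides.} Lemma~\ref{lem:curves} provides disjoint curves $\Gamma_p(\sigma)$, for $\delta\le p\le\pi/2-\delta$, parametrised by arclength $\sigma\in[0,L]$. They all have the same length $L$. The curve $\Gamma_p$ leaves $\rho=2$ along the ray $\theta=p$ and returns along the ray $\theta=-p$. Its curvature $K_p$ vanishes outside $[3,L-3]$ and is not identically zero.

Choose smooth positive functions $\Lambda_p$ on $[0,L]$ as follows. On $[0,2]\cup[L-2,L]$, put $\Lambda_p=1$. On $[3,L-3]$, put $\Lambda_p=(\int K_p^2\,d\sigma)^{1/2}$. On the two remaining intervals, interpolate, and add a nonnegative bump to make $\int\Lambda_p$ equal to a fixed large constant $\Lambda_*$. Then
\begin{equation}\label{eq:tuning}
\int_0^L\Lambda_p\,d\sigma=\Lambda_*,\qquad\int_0^L\frac{K_p^2}{\Lambda_p^2}\,d\sigma=1\qquad\text{for all }p .
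\end{equation}
We can keep $1/\Lambda_p$, $\Lambda_p$ and all derivatives of $\Lambda_p$ bounded uniformly in $p$.

For $\theta_j\in[\delta,\pi/2-\delta]$, use normal coordinates around the dilated curve $R\Gamma_{\theta_j}$: the arclength $s=R\sigma$ and the signed distance $y$. Put $Y:=\eps y$. The map $(\sigma,p)\mapsto\Gamma_p(\sigma)$ is an embedding, so distinct dilated curves are at distance at least a constant times $R\vartheta=M/\eps$. Hence, for a small fixed $c>0$, the tubes $\{|Y|<3cM\}$ are pairwise disjoint. We also take $c$ so small that their radial parts lie in $|\theta\mp\theta_j|\le\vartheta/4$.

Fix $\chi_1\in C_c^\infty(-3/2,3/2)$ with values in $[0,1]$ and equal to one on $[-1,1]$. On the $j$th tube, set
\[
W^G:=\eps^2\Lambda_{\theta_j}(\sigma)^2\,Y^2\,\chi_1\big(Y/(2cM)\big).
\]
Outside the tubes, set $W^G:=0$. With a cutoff $\chi_2(\rho)\in[0,1]$ equal to one for $\rho\le3$ and to zero for $\rho\ge4$, define
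\[
W_R:=\chi_2W^T+(1-\chi_2)W^G .
\]
This function is smooth, nonnegative and supported in $1\le\rho\le8$. It is $O(\eps^2M^2)$, and each derivative gains at least a factor $(R\vartheta)^{-1}\le\eps$. This proves (i).

On the outward radial part of a tube, we have $y=r\sin(\theta-\theta_j)$ up to sign, while $W^T=\eps^4r^2(\theta-\theta_j)^2$. The same holds on the return part with $-\theta_j$. Therefore, along the whole of each tube,
\begin{equation}\label{eq:core}
W_R=\eps^2\Lambda_{\theta_j}^2Y^2+O(\eps^2M^2\vartheta^2)\qquad\text{for }|Y|\le2cM .
\end{equation}

\subsection{The wave in the taper}

Let $1/2\le\rho\le3$ and $t:=\theta/\vartheta$. On the support of $b$ and $b_-$,
\[
r^{1/2}\mathcal L\,r^{-1/2}=-\eps^6\partial_\rho^2+\eps^2h^T(\rho)-\omega^2-\frac1{4r^2},
\]
where
\[
h^T(\rho):=(\rho M)^{-2}\big(-\partial_t^2+\lambda Q(t)\big),\qquad\lambda:=q\,g(\rho)\rho^4M^4 .
\]
Consider $h^T$ on even $1$-periodic functions of $t$. Let $\varphi^T$ be its positive normalised ground state and $e^T$ the eigenvalue. Let $\psi^T(\rho,t)$ be the function of Lemma~\ref{lem:adiab}, with the phase integral starting at $\rho=1$. For $\rho\le1$ we have $\lambda=0$, and so $\psi^T=1$.

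By Lemma~\ref{lem:ground}(a), the eigenvalue, the ground state, the corrector $\varphi_1$ and their $\rho$-derivatives are all $\tO(1)$. For the two functions, this holds in $H^2(\R/\mathbb Z)$. Define
\[
v^T:=r^{-1/2}\Big(b(\theta)\,e^{i\omega r}\psi^T+b_-(\theta)\,e^{-i\omega r}\overline{\psi^T}\Big).
\]
When we apply $\mathcal L$, the terms in which no derivative falls on $b$ or $b_-$ have relative size $\tO(\eps^4)$, by Lemma~\ref{lem:adiab} and its complex conjugate. The remaining terms, and the term $1/(4r^2)$, carry a factor $r^{-2}\vartheta^{-1}=\tO(\eps^4)$ or $r^{-2}$. Hence, on $1/2\le\rho\le3$,
\begin{equation}\label{eq:taper}
\|\mathcal Lv^T\|=\tO(\eps^4R^{1/2}),\qquad\|v^T\|\le\big(4\|b\|+o(1)\big)R^{1/2}.
\end{equation}

We record the form of $v^T$ at the end of the taper. Set
\[
G(Y):=\Big(\frac{\sqrt q}\pi\Big)^{1/4}e^{-\sqrt q\,Y^2/2},\qquad\Theta^T:=\frac1{2\omega\eps}\int_1^2e^T\,d\rho .
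\]
For $2\le\rho\le3$, Lemma~\ref{lem:ground}(b) shows that $e^T=\sqrt q$, and that $\varphi^T=(\rho M)^{1/2}G(\rho Mt)$ in $L^2(-1/2,1/2)$. Both identities hold up to errors $O(e^{-c'M^2})$ with $c'>0$, which are smaller than any power of $1/R$. On the sector $|\theta-\theta_j|<\vartheta/2$, let
\[
Z_j:=\Big(\frac MR\Big)^{1/2}\exp\Big(i\omega r-i\Theta^T-\frac{i\sqrt q\,(\rho-2)}{2\omega\eps}\Big)\,G\big(\eps r(\theta-\theta_j)\big),
\]
and let $Z_j:=0$ elsewhere. Replacing $b(\theta)$ by $b(\theta_j)$ costs $O(\vartheta)$, and dropping the corrector costs $\tO(\eps)$. Thus, in $L^2$ of the shell $2\le\rho\le3$,
\begin{equation}\label{eq:exit}
v^T=\sum_j\big(b(\theta_j)Z_j+b_-(\theta_j)\overline{Z_j}\big)+\tO(\eps R^{1/2}).
\end{equation}

\subsection{The waves in the guides}

For each $j$ with $\delta\le|\theta_j|\le\pi/2-\delta$, we send a wave from the ray $\theta_j$ to the ray $-\theta_j$. If $j<0$, we use the tube with index $|j|$ and reverse its orientation. This does not affect \eqref{eq:tuning}. We drop the index from $K$ and $\Lambda$.

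The curvature of the dilated curve is $\kappa=\eps^3K(\sigma)$. With $J:=1-\kappa y=1-\eps^2KY$,
\[
\Delta_2=J^{-2}\partial_s^2+J^{-3}\kappa'(s)\,y\,\partial_s+\partial_y^2-J^{-1}\kappa\,\partial_y .
\]
The relevant transverse operator on $L^2(\R_Y)$ is
\[
h^G(\sigma):=-\partial_Y^2+q\Lambda^2Y^2+2\omega^2KY .
\]
It is a shifted harmonic oscillator, whose ground state and lowest eigenvalue are
\[
\varphi^G=\Lambda^{1/4}G\Big(\Lambda^{1/2}\Big(Y+\frac{\omega^2K}{q\Lambda^2}\Big)\Big),\qquad e^G=\sqrt q\,\Lambda-\frac{\omega^4K^2}{q\Lambda^2}.
\]
By \eqref{eq:tuning}, the accumulated phase
\begin{equation}\label{eq:phaseG}
\Theta^G:=\frac1{2\omega\eps}\int_0^Le^G\,d\sigma=\frac{\sqrt q\,\Lambda_*-\omega^4/q}{2\omega\eps}
\end{equation}
is the same for all guides, at every frequency.

Let $\psi_j(\sigma,Y)$ be the function of Lemma~\ref{lem:adiab} for $h^G$, with the phase integral starting at $\sigma=0$. The corrector is a polynomial of degree at most two times $\varphi^G$. Its coefficients are bounded together with their derivatives. Define
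\[
v_j:=\Big(\frac MR\Big)^{1/2}b(\theta_j)\,e^{2i\omega R-i\Theta^T}\,e^{i\omega s}\,\psi_j(\sigma,Y)\,\chi_1\big(Y/(cM)\big),\qquad v^G:=\sum_jv_j .
\]
Then $\|v_j\|^2=(1+o(1))\,LR\vartheta\,|b(\theta_j)|^2$. Each tube carries two waves, so a Riemann sum gives
\begin{equation}\label{eq:normG}
\|v^G\|^2\le\big(2L\|b\|^2+o(1)\big)R .
\end{equation}

We now estimate $\mathcal Lv_j$, measuring every term relative to $\|v_j\|$.
\begin{itemize}
\item Derivatives of $\chi_1$ contribute $O(e^{-c'M^2})$, by Gaussian decay.
\item By \eqref{eq:core}, replacing $W_R$ by $\eps^2\Lambda^2Y^2$ costs $\tO(\eps^6)$.
\item The two first-order terms of $\Delta_2$ contribute $\tO(\eps^5)$ and $\tO(\eps^4)$.
\item We have $J^{-2}-1=2\eps^2KY+\tO(\eps^4)$, and $-\partial_s^2$ acts on $v_j$ as $\omega^2+\tO(\eps^2)$. Hence $-(J^{-2}-1)\partial_s^2$ acts as $2\omega^2\eps^2KY+\tO(\eps^4)$.
\end{itemize}
What remains is the operator $-\eps^6\partial_\sigma^2+\eps^2h^G-\omega^2$ applied to $e^{i\omega R\sigma}\psi_j$. This is $O(\eps^4)$ by Lemma~\ref{lem:adiab}. Summing over $j$, we obtain
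\begin{equation}\label{eq:guide}
\|\mathcal Lv^G\|=\tO(\eps^4R^{1/2})\qquad\text{on }\rho\ge7/3 .
\end{equation}

\subsection{Matching}

We can now define the phase:
\begin{equation}\label{eq:Theta}
\Theta_R:=\omega(L+4)R-2\Theta^T-\Theta^G .
\end{equation}
Lemma~\ref{lem:ground}(a) gives $|e^T|+|\partial_\omega e^T|\le CM^2$. Together with \eqref{eq:phaseG}, this yields $\Theta_R'=(L+4)R+\tO(R^{1/3})$, which is (ii).

Consider the shell $7/3\le\rho\le8/3$. Each guide crosses it twice, along radial segments on which $K=0$, $\Lambda=1$, $\varphi^G=G$ and $e^G=\sqrt q$.

On the outward crossing,
\[
s+2R=r\cos(\theta-\theta_j)=r+O(R\vartheta^2),\qquad|Y|=\eps r|\theta-\theta_j|+O(M\vartheta^2).
\]
Since $R\vartheta^2=\eps M^2$, it follows that $v_j=b(\theta_j)Z_j$ up to a relative error $\tO(\eps)$.

On the return crossing,
\[
s=(L+2)R-r+O(R\vartheta^2),\qquad\frac1{2\omega\eps}\int_0^\sigma e^G=\Theta^G-\frac{\sqrt q\,(\rho-2)}{2\omega\eps}+\tO(\eps^3).
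\]
By \eqref{eq:Theta}, and again up to a relative error $\tO(\eps)$,
\[
v_j=e^{i\Theta_R}\,b(\theta_j)\,\overline{Z_{-j}}=b_-(\theta_{-j})\,\overline{Z_{-j}} .
\]

Comparison with \eqref{eq:exit} shows that the outgoing parts of $v^T$ and $v^G$ agree up to $\tO(\eps R^{1/2})$ on this shell. So do the incoming parts. On each of these parts, $\partial_r$ acts as $\pm i\omega$ up to a relative error $\tO(\eps^2)$. Therefore
\begin{equation}\label{eq:match}
\|v^T-v^G\|+\|\partial_r(v^T-v^G)\|=\tO(\eps R^{1/2})\qquad\text{on }7/3\le\rho\le8/3 .
\end{equation}

Take a cutoff $\chi_3(\rho)\in[0,1]$ equal to one for $\rho\le7/3$ and to zero for $\rho\ge8/3$, and set
\[
v:=\chi_3v^T+(1-\chi_3)v^G .
\]
Then
\[
\mathcal Lv=\chi_3\mathcal Lv^T+(1-\chi_3)\mathcal Lv^G-[\Delta_2,\chi_3](v^T-v^G).
\]
The commutator has coefficients $O(R^{-1})=O(\eps^3)$. Thus \eqref{eq:taper}, \eqref{eq:guide} and \eqref{eq:match} give the residual bound \eqref{eq:goal}. The norm bound in \eqref{eq:Phi2} follows from \eqref{eq:taper} and \eqref{eq:normG}, because $L$ is an absolute constant and $\|b\|=\|a\|$. Finally, \eqref{eq:Phi1} holds because $\psi^T=1$ for $\rho\le1$. This proves (iii). \qed

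\section{Conclusions and outlook}\label{sec:conc}

In dimensions $d\ge2$, a perturbation of size $|x|^{-2/3}$, up to logarithms, can remove the entire a.c.\ spectrum. The one-dimensional threshold $1/2$ therefore does not carry over. The reason is geometric: in two or more dimensions, a wave can be turned around without being backscattered. In particular, the LAP of \cite{AGPP} cannot be extended to all coefficients satisfying Assumption~\ref{assm}, even though they are smooth and tend to constants.

Two questions remain. First, under the sole hypothesis $V=O(|x|^{-\gamma})$, the critical exponent for the survival of a.c.\ spectrum now lies in $[2/3,1]$. We do not know its value. By Remark~\ref{rem:sharp}, improving the lower bound would require potentials that vary on scales shorter than $|x|^{1/3}$. Second, Theorem~\ref{thm:LAP}(a) rules out convergence to a field that radiates. It does not decide whether, at a typical frequency, $e^{i\omega t}u$ converges to a field that does not.

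\appendix
\section{}\label{app}

This appendix contains the three lemmas used in Section~\ref{sec:mirror}. In the first one, $(\rho,\theta)$ are polar coordinates in the Euclidean plane. The lengths are adjusted by corrugations, as in the Nash--Kuiper construction.

\begin{lem}\label{lem:curves}
There is an absolute constant $L$ with the following property. For each $\delta\in(0,1/4)$, there is a smooth embedding
\[
[0,L]\times[\delta,\pi/2-\delta]\ni(\sigma,p)\longmapsto\Gamma_p(\sigma),\qquad|\partial_\sigma\Gamma_p|=1 .
\]
The first and last pieces of length $3$ of $\Gamma_p$ are the radial segments $\{2\le\rho\le5,\ \theta=p\}$ and $\{2\le\rho\le5,\ \theta=-p\}$. The rest of $\Gamma_p$ lies in $\{5\le\rho<8,\ |\theta|<\pi/2-\delta/2\}$.
\end{lem}

\begin{proof}
Fix a smooth convex set $\mathcal C\subset\{x_1\le1,\ |x_2|\le1\}$ that contains the origin in its interior and coincides with the strip $|x_2|\le1$ for $x_1\le0$. In the $(\rho,\theta)$ coordinate plane, take the part of $(6,0)+p\,\partial\mathcal C$ with $\rho\ge2$. These curves form an embedded family. They are radial for $\rho\le6$. Their Euclidean lengths $L_0(p)$ are smooth in $p$ and bounded by an absolute constant, which we call $L-1$.

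Fix a nonzero real function $\phi\in C_c^\infty(5,6)$. For $5\le\rho\le6$, replace the segments $\theta=\pm p$ by the graphs
\[
\theta=\pm\big(p+n^{-1}z\,\phi(\rho)\sin n\rho\big),\qquad z\ge0 .
\]
This adds the length
\[
\ell_n(z)=2\int_5^6\Big(\sqrt{1+\rho^2z^2(\phi\cos n\rho+n^{-1}\phi'\sin n\rho)^2}-1\Big)\,d\rho .
\]
By averaging, $\ell_n$ converges in $C^1_{\rm loc}$ to a function $\ell$ with $\ell(0)=0$, $\ell'>0$ on $(0,\infty)$ and $\ell(\infty)=\infty$. Since $1\le L-L_0(p)\le L$, for large $n$ the equation $\ell_n(z)=L-L_0(p)$ has a smooth solution $z_n(p)$. It is bounded in $C^1$ uniformly in $n$.

The displacement of the graphs and its $p$-derivative are thus $O(1/n)$. For a large fixed $n$, the family remains embedded and stays in the required region. All its curves have length $L$, and we parametrise them by arclength.
\end{proof}

The next lemma is the usual first-order adiabatic approximation.

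\begin{lem}\label{lem:adiab}
Let $h(\sigma)$ be a smooth family of real self-adjoint operators. Let $e(\sigma)$ be a simple isolated eigenvalue, with a smooth real normalised eigenfunction $\varphi(\sigma)$. Let $\varphi_1\perp\varphi$ solve $(h-e)\varphi_1=\partial_\sigma\varphi$, and set
\[
E:=\exp\Big(-\frac i{2\omega\eps}\int^\sigma e\Big),\qquad\psi:=E\,(\varphi+2i\omega\eps\varphi_1).
\]
If $R\eps^3=1$, then
\begin{equation}\label{eq:adiab}
\big(-\eps^6\partial_\sigma^2+\eps^2h-\omega^2\big)\big(e^{i\omega R\sigma}\psi\big)=e^{i\omega R\sigma}\big(4\omega^2\eps^4E\,\partial_\sigma\varphi_1-\eps^6\partial_\sigma^2\psi\big).
\end{equation}
In particular, if $e$, $\varphi$, $\varphi_1$ and their first two $\sigma$-derivatives are bounded by $B\ge1$, then for $\omega\in I$ and $\eps\le1$ the right-hand side is $O(B^3\eps^4)$.
\end{lem}

\begin{proof}
The corrector exists because $\partial_\sigma\varphi\perp\varphi$. The left-hand side of \eqref{eq:adiab} equals
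\[
e^{i\omega R\sigma}\big(\eps^2(h-2i\omega\eps\partial_\sigma)\psi-\eps^6\partial_\sigma^2\psi\big).
\]
Moreover,
\[
(h-2i\omega\eps\partial_\sigma)\psi=E\,(h-e-2i\omega\eps\partial_\sigma)(\varphi+2i\omega\eps\varphi_1)=4\omega^2\eps^2E\,\partial_\sigma\varphi_1 .
\]
This proves \eqref{eq:adiab}. The bound follows from $\partial_\sigma^2\psi=O(B^3\eps^{-2})$.
\end{proof}

\begin{lem}\label{lem:ground}
Let $Q$ be as in Section~\ref{sec:mirror}. For $\lambda\ge0$, consider $B_\lambda:=-\partial_t^2+\lambda Q$ on even functions on $\R/\mathbb Z$. Let $E_\lambda$ be its lowest eigenvalue and $\varphi_\lambda>0$ the normalised ground state.
\begin{itemize}
\item[(a)] The rest of the spectrum lies in $[E_\lambda+4,\infty)$. We have $E_0=0$ and $0\le\partial_\lambda E_\lambda\le\max Q$. All $\lambda$-derivatives of $E_\lambda$, of $\varphi_\lambda\in H^2$ and of the reduced resolvent $L^2\to H^2$ are polynomially bounded in $\lambda$.
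\item[(b)] There is $c>0$ such that, as $\lambda\to\infty$,
\[
E_\lambda=\sqrt\lambda+O(e^{-c\sqrt\lambda}),\qquad\big\|\varphi_\lambda-(\sqrt\lambda/\pi)^{1/4}e^{-\sqrt\lambda\,t^2/2}\big\|_{L^2(-1/2,1/2)}=O(e^{-c\sqrt\lambda}).
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) On $[0,1/2]$, the function $\varphi_\lambda''=(\lambda Q-E_\lambda)\varphi_\lambda$ is first nonpositive and then nonnegative. Since $\varphi_\lambda'$ vanishes at both endpoints, $\varphi_\lambda$ is nonincreasing there. For a smooth even function $f$, the Cauchy--Schwarz inequality then gives
\[
\int_0^{1/2}|f-f(0)|^2\varphi_\lambda^2\,dt\le\int_0^{1/2}t\int_0^t|f'(s)|^2\varphi_\lambda(s)^2\,ds\,dt\le\frac14\int_0^{1/2}|f'|^2\varphi_\lambda^2\,dt .
\]
The gap follows from the identity $\langle(B_\lambda-E_\lambda)f\varphi_\lambda,f\varphi_\lambda\rangle=\int|f'|^2\varphi_\lambda^2$.

We have $\partial_\lambda E_\lambda=\int Q\varphi_\lambda^2$. The perturbation $Q$ is bounded and the gap is uniform. Differentiating the Riesz formulas for the spectral projection and the reduced resolvent therefore gives uniform $L^2$ bounds on all $\lambda$-derivatives. The equation upgrades them to polynomial bounds in $H^2$.

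(b) Let $G_\lambda$ be the Gaussian in the statement, multiplied by an even nonnegative cutoff supported in $|t|\le1/4$ and equal to one near $0$. Then
\[
\|(B_\lambda-\sqrt\lambda)G_\lambda\|=O(e^{-c\sqrt\lambda}).
\]
We have $\varphi_\lambda(0)=\max\varphi_\lambda\ge1$, and $\varphi_\lambda'$ is polynomially bounded by (a). Hence $\langle\varphi_\lambda,G_\lambda\rangle\ge\lambda^{-C}$ for large $\lambda$. Pairing $(B_\lambda-\sqrt\lambda)G_\lambda$ with $\varphi_\lambda$ gives the estimate for $E_\lambda$, with a smaller $c$. The gap then shows that the component of $G_\lambda$ orthogonal to $\varphi_\lambda$ is exponentially small. Normalisation and positivity give the second estimate.
\end{proof}

\end{document}
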